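\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\kht}{\mathscr{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The projective Hilbert transform on $\SL_2(\R)$]{The projective Hilbert transform on $\SL_2(\R)$ is unbounded for $p \ne 2$}
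\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Hilbert transform, noncommutative $L_p$ space, Fourier multiplier, Haagerup inequality}
\subjclass[2020]{Primary: 43A22, 46L52. Secondary: 22E30, 42A50.}

\begin{abstract}
Parcet, de la Salle and Tablate showed that the sign of the lower left matrix entry is, up to translations, the only local Hilbert transform on $\SL_2(\R)$, and left open whether it is a global $L_p$ Fourier multiplier. We prove that it is not, unless $p = 2$. In fact, the odd part of every $L_p$ multiplier on $\SL_2(\R)$ decays in mean at infinity, and we find the optimal rate. On a subgroup with the discrete topology, the same transform is bounded for $p \ne 2$ exactly when the subgroup is amenable. The proofs start from an extension of the product rule that Ba\~nuelos and Kwa\'snicki used for the Riesz--Titchmarsh transform.
\end{abstract}

\maketitle

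\section{Introduction and statement of main results}

A Hilbert transform on a group is a Fourier multiplier whose symbol jumps between $-1$ and $1$ across a hypersurface. We study the one that comes from the action of $G = \SL_2(\R)$ on the projective line:
\begin{equation}
 \kht f(g) = S(g) f(g), \qquad S \begin{pmatrix} a & b \\ c & d \end{pmatrix} = \sign c .
\end{equation}
Here $f$ is regarded as the kernel of a convolution operator, and $\norm{f}_p$ is the norm of this operator in the noncommutative $L_p$ space of the group von Neumann algebra. For a bounded measurable symbol $m$, we write $\norm{m}_{M_p}$ for the best constant in the inequality $\norm{m f}_p \le \norm{m}_{M_p} \norm{f}_p$.

On the rotation subgroup $K = \mathrm{SO}(2)$ the symbol $S$ is $\sign \sin t$ and the $L_p$ space is $\ell^p(\Z)$. There $\kht$ is, up to a unimodular factor, Kak's variant of the Riesz--Titchmarsh transform. Its norm is $\cot \frac{\pi}{2p}$ for $2 \le p < \infty$. This was proved by R.~Ba\~nuelos and M.~Kwa\'snicki~\cite{BanKwa} for even $p$, and recently by Z.~Long~\cite{Lon} in general.

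On the whole of $G$, J.~Parcet, M.~de la Salle and E.~Tablate proved that for $p \in (1, \infty)$, $p \ne 2$, the function $\frac12 (1 + S)$ is, up to translations, the only idempotent with smooth boundary that is \emph{locally} a completely bounded $L_p$ multiplier; see Corollary~B2(iii) in~\cite{PST}. On the universal cover of $G$, the corresponding half-space defines a \emph{global} multiplier, by a Cotlar identity~\cite{GPX,PST}. The global question on $\SL_2(\R)$ itself was left open. We answer it in the negative.

\begin{theorem}
\label{thm:main}
If $p \in [1, \infty]$ and $p \ne 2$, then $\norm{S}_{M_p} = \infty$ on $\SL_2(\R)$. More generally, $\norm{1_\Omega}_{M_p} = \infty$ for every measurable set $\Omega$ that contains exactly one of $g$ and $-g$ for almost every $g$.
\end{theorem}

The obstruction is the parity of $S$ and has nothing to do with its jump. Call $f$ \emph{odd} if $f(-g) = -f(g)$ and \emph{even} if $f(-g) = f(g)$. Let $\Delta_r$ be the diagonal matrix with entries $e^{r/2}$, $e^{-r/2}$, and let $r(g) \ge 0$ be determined by $g \in K \Delta_{r(g)} K$. Thus $r(g)$ is the hyperbolic distance from $i$ to $g \cdot i$. Throughout, $C$ denotes a positive absolute constant, not always the same.

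\begin{theorem}
\label{thm:decay}
For every symbol $m$ on $G$, every $p \in [1, \infty]$ and every $R \ge 1$,
\begin{equation}
\label{eq:decay}
 \biggl( \frac1R \int_R^{2R} \!\! \int_{K \times K} \lvert m(k \Delta_r k') - m(-k \Delta_r k') \rvert^2 \, dk \, dk' \, dr \biggr)^{1/2} \le \frac{C \norm{m}_{M_p}}{R^{\lvert 1 - 2/p \rvert}} .
\end{equation}
The rate is optimal: for every $R \ge 1$ there is an odd symbol $m$ such that $\lvert m(g) \rvert \ge 1/e$ when $r(g) \le 2R$, and $\norm{m}_{M_p} \le C R^{\lvert 1 - 2/p \rvert}$ for all $p$.
\end{theorem}

No smoothness, invariance or complete boundedness is assumed here. The main step is an improvement of Haagerup's inequality. For general functions supported in the ball $\{r \le R\}$, the norm of the convolution operator can be as large as a multiple of $R^{3/2} \norm{f}_2$. For odd functions a full power of $R$ is saved.

\begin{theorem}
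\label{thm:odd}
If $R \ge 1$ and $f \in L^2(G)$ is odd and supported in $\{r \le R\}$, then $\norm{f}_\infty \le C R^{1/2} \norm{f}_2$.
\end{theorem}

We also settle the question for all subgroups of $G$ with the discrete topology. In particular, $\kht$ is unbounded on $\SL_2(\Z)$ and on every lattice.

\begin{theorem}
\label{thm:sub}
Let $\Gamma$ be a subgroup of $\SL_2(\R)$, equipped with the discrete topology, and let $p \in (1, \infty)$, $p \ne 2$. Then $\kht$ is bounded on the $L_p$ space of $\Gamma$ if and only if $\Gamma$ is amenable.
\end{theorem}

Theorem~\ref{thm:decay} puts no restriction on even symbols, and we make no claim about them. For background on noncommutative $L_p$ spaces, see~\cite{PisXu}.

\smallskip

Section~\ref{sec:pre} fixes notation and proves the product rule. Earlier work is discussed in Section~\ref{sec:hist}, and the method is explained in Section~\ref{sec:idea}. We prove Theorem~\ref{thm:sub} in Section~\ref{sec:turns}, Theorem~\ref{thm:odd} in Section~\ref{sec:sines}, and Theorems~\ref{thm:decay} and~\ref{thm:main} in Section~\ref{sec:decay}.

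\section{Preliminaries}
\label{sec:pre}

All groups below are unimodular, and their von Neumann algebras carry the Plancherel trace. For a square integrable $f$, let $\lambda(f)$ be the operator $h \mapsto f * h$, and let $\norm{f}_p \in [0, \infty]$ be its $L_p$ norm. Thus $\norm{f}_2$ is the usual $L^2$ norm, while $\norm{f}_\infty$ always means the operator norm of $\lambda(f)$. The norm $\norm{m}_{M_p}$ is tested on square integrable $f$ with $\norm{f}_p < \infty$. Translations preserve all these norms, and $\norm{f}_4^2 = \norm{f^* * f}_2$, where $f^*(g) = \overline{f(g^{-1})}$.

With $1/p + 1/p' = 1$ and $1/p = (1 - \theta)/p_0 + \theta/p_1$, $\theta \in [0, 1]$, H\"older's inequality gives
\begin{equation}
\label{eq:holder}
 \biggl\lvert \int f \, \overline{h} \biggr\rvert \le \norm{f}_p \norm{h}_{p'} , \qquad \norm{f}_p \le \norm{f}_{p_0}^{1 - \theta} \norm{f}_{p_1}^\theta .
\end{equation}
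Duality, complex conjugation and interpolation give
\begin{equation}
\label{eq:interp}
 \norm{m}_{M_p} = \norm{m}_{M_{p'}} , \qquad \norm{m}_{M_p} \le \norm{m}_{M_{p_0}}^{1 - \theta} \norm{m}_{M_{p_1}}^\theta ,
\end{equation}
and $\norm{m}_{M_2}$ is the essential supremum of $\lvert m \rvert$. Our lower bounds come from the following standard observation.

\begin{lemma}
\label{lem:test}
Let $\phi$ be continuous, positive definite and square integrable, with $\phi(e) = 1$. If $f$ is square integrable and $p \in [2, \infty]$, then
\[
 \biggl\lvert \int f \, \overline{\phi} \biggr\rvert \le \norm{f}_p \norm{\phi}_2^{2/p} .
\]
\end{lemma}

\begin{proof}
By Godement's theorem (Theorem~13.8.6 in~\cite{Dix}), $\phi = \psi * \psi^*$ for a square integrable $\psi$. Hence $\norm{\phi}_1 \le \norm{\psi}_2^2 = \phi(e) = 1$. By~\eqref{eq:holder}, $\norm{\phi}_{p'} \le \norm{\phi}_2^{2/p}$, and the claim follows.
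\end{proof}

We use two classical facts about $G$; see~\cite{Kna}. In the coordinates $k \Delta_r k'$, Haar measure is a constant multiple of $\sinh r \, dk \, dr \, dk'$. The Harish-Chandra function $\Xi$ is continuous and positive definite, $\Xi(e) = 1$, and
\begin{equation}
\label{eq:xi}
 C^{-1} (1 + r) e^{-r/2} \le \Xi(g) \le C (1 + r) e^{-r/2} , \qquad r = r(g) .
\end{equation}
We also need the odd function $\alpha(g) = \frac12 (a + d + i (c - b))$. Since $a^2 + b^2 + c^2 + d^2 = 2 \cosh r(g)$, we have $\lvert \alpha(g) \rvert = \cosh \frac{r(g)}{2}$. Write $g \cdot i = i z_g$ and $y_g = \re z_g > 0$. The next lemma is well known.

\begin{lemma}
\label{lem:alpha}
There is a continuous unimodular function $g \mapsto u_g$ such that
\begin{equation}
\label{eq:alpha}
 \alpha(g^{-1} h) = \overline{u_g} \, u_h \, \frac{\overline{z_g} + z_h}{2 \sqrt{y_g y_h}} .
\end{equation}
For every $\eps > 0$, the function $\lvert \alpha \rvert^{-\eps}$ is positive definite.
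\end{lemma}

\begin{proof}
Let $v_g = g (i, 1)^T = (c i + d) (i z_g, 1)^T$. A direct calculation gives $\det(\overline{v_e}, v_g) = -2 i \alpha(g)$, and so $\det(\overline{v_g}, v_h) = -2 i \alpha(g^{-1} h)$. Since $\lvert c i + d \rvert = y_g^{-1/2}$, this is~\eqref{eq:alpha} with $u_g = (c i + d) / \lvert c i + d \rvert$.

Put $Z = \overline{z_g} + z_h$. The kernel $Z^{-\eps/2}$ is a positive multiple of $\int_0^\infty e^{-t Z} t^{\eps/2 - 1} dt$, so it is positive definite, and so is its conjugate. Hence the kernel $\lvert \alpha(g^{-1} h) \rvert^{-\eps} = (4 y_g y_h)^{\eps/2} Z^{-\eps/2} \overline{Z}{}^{-\eps/2}$ is positive definite too.
\end{proof}

Let $e_1 = (1, 0)^T$. Then $S(g) = \sign \det(e_1, g e_1)$, and therefore
\begin{equation}
\label{eq:det}
 S(g^{-1} h) = \sign \det(g e_1, h e_1) , \qquad S(g^{-1}) = -S(g) .
\end{equation}

\begin{lemma}
\label{lem:schur}
On $G$ and on each of its subgroups, the Schur multiplier with symbol $S(g h^{-1})$ is bounded on the Schatten class $S_p$ for every $p \in (1, \infty)$.
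\end{lemma}

\begin{proof}
Write $g^{-1} e_1$ as a positive multiple of $\sigma_g (\cos \vartheta_g, \sin \vartheta_g)^T$, where $\sigma_g = \pm 1$ and $\vartheta_g \in [0, \pi)$. By~\eqref{eq:det}, $S(g h^{-1}) = \sigma_g \sigma_h \sign(\vartheta_h - \vartheta_g)$. The signs $\sigma_g$, $\sigma_h$ act isometrically. The last factor is a difference of two triangular truncations, which are bounded on $S_p$ by Matsaev's theorem (Chapter~III of~\cite{GohKre}).
\end{proof}

We come to the \emph{product rule}. Let $\PP$ be the projective line, and let $o \in \PP$ be the line through $e_1$. For nonzero vectors $u, v, w$ put
\[
 \omega(u, v, w) = \sign \bigl( \det(u, v) \det(v, w) \det(u, w) \bigr) .
\]
This depends only on the three lines. As a function on $\PP^3$ it is $G$-invariant and alternating, and it is locally constant on triples of distinct points. For bounded compactly supported $f$ and $h$, on $G$ or on a subgroup $\Gamma$ with counting measure, define
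\[
 (f \circledast h)(g) = \int \omega(o, k o, g o) \, f(k) \, h(k^{-1} g) \, dk .
\]

\begin{lemma}
\label{lem:product}
At every point $g$ such that $S(g) \ne 0$, we have
\begin{equation}
\label{eq:product}
 \kht f * \kht h = \kht[f \circledast h] .
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:det}, $\omega(o, k o, g o) = S(k) S(k^{-1} g) S(g)$. Multiply both sides by $S(g) f(k) h(k^{-1} g)$, use $S(g)^2 = 1$, and integrate over $k$.
\end{proof}

\section{Historical remarks}
\label{sec:hist}

Product rules for Hilbert transforms go back to Titchmarsh~\cite{Tit} and Cotlar~\cite{Cot}. Our model is Lemma~2.6 in~\cite{BanKwa}. In terms of symbols on the circle $K$, it says that almost everywhere
\begin{equation}
\label{eq:bk}
 S(t) S(s) = S(t + s) \bigl( H(t) + H(s) - H(t + s) \bigr) ,
\end{equation}
where $H$ is the $\pi$-periodic sawtooth equal to $1 - \frac2\pi t$ on $(0, \pi)$. Ba\~nuelos and Kwa\'snicki use~\eqref{eq:bk} to develop a power of the transform of a sequence, and then apply H\"older's inequality and the known norm of the multiplier $H$.

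The bracket in~\eqref{eq:bk} is the restriction of $\omega$ to $K$. So~\eqref{eq:product} is the form of their rule that survives on $G$. The function $\omega$ is the classical orientation cocycle; see~\cite{BarGhy}. On $\SL_2(\Z)$ it can still be written like the bracket in~\eqref{eq:bk}, with one third of the Rademacher function in place of $H$~\cite{RadGro}, but that function is unbounded.

Noncommutative Cotlar identities gave bounded Hilbert transforms on free groups in the work of Mei and Ricard~\cite{MeiRic}, and on groups acting on tree-like structures in the work of Gonz\'alez-P\'erez, Parcet and Xia~\cite{GPX}. Here a product rule is used to disprove boundedness.

For amenable groups, Fourier multipliers are controlled by the corresponding Schur multipliers~\cite{NeuRic,CasSal}. Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang~\cite{GPPW} recently showed, with radial symbols, that this fails on free groups; see also Arhancet~\cite{Arh}. By Lemma~\ref{lem:schur}, the non-radial symbol $S$ is another example of this failure. It works for all $p \in (1, \infty) \setminus \{2\}$ at once, and on a connected group. In particular, Theorem~\ref{thm:main} cannot be reached through Schur multipliers, which are the source of the unboundedness results in~\cite{PST} and of the decay theorems in higher rank~\cite{LafSal,PRS}.

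Haagerup's inequality appeared in~\cite{Haa}; for Lie groups see~\cite{ChaPitSal}. Testing a multiplier on radial functions near the edge of the spectrum is a device used on free groups by Bo\.zejko and Fendler~\cite{BozFen}. The coordinates of Section~\ref{sec:sines} are those of the theory of Bessel functions of representations~\cite{CogPia}.

\section{Idea of the proof}
\label{sec:idea}

This section is informal. As in~\cite{BanKwa}, we develop a power of $\kht f$ by the product rule before estimating anything, and then apply H\"older's inequality. The square turns out to be enough.

Let $f(g) = e^{-r(g)/2}$ on the ball of radius $R$. The value $(f * f)(g)$ is an integral over triangles with base $[i, g \cdot i]$. A large hyperbolic triangle looks like a tripod. There are about $R$ positions for its branch point on the base, and about $R$ lengths for its third leg. All of them contribute equally, so $f * f$ has size $R^2 f$.

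In $f \circledast f$ each tripod is counted with the sign $\omega$, which records on which side of the base the third leg lies. The two sides nearly cancel. By the product rule, the square of $\kht f$ is therefore much smaller than the square of $f$. Since $\kht f$ and $f$ have the same $L_2$ norm, H\"older's inequality makes $\norm{\kht f}_p$ much smaller than $\norm{f}_p$ for $p > 2$. But $\kht$ is an involution, so it cannot be bounded.

On a free subgroup the tripods are exact, and the cancellation is that of a sum of martingale differences. On $G$ we need it for all even $f$, not just radial ones. After a partial Fourier transform, the ordinary product has a kernel $\cos \Phi$ and the product $\circledast$ has the kernel $\sin \Phi$. The large region where $\Phi$ is small contributes to the former and not to the latter.

\begin{remark}
The exponent in Theorem~\ref{thm:decay} can be guessed from the Plancherel formula~\cite{Kna}. The densities of the even and odd principal series are multiples of $\nu \tanh \pi \nu$ and $\nu \coth \pi \nu$. The interval $(0, 1/R)$ thus has measure of order $R^{-3}$ in one series and $R^{-1}$ in the other, and an odd symbol exchanges the two series. The proofs do not use this.
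\end{remark}

\section{Turns and free subgroups}
\label{sec:turns}

Suppose that $\Gamma \subset G$ is not amenable. Elementary subgroups of $G$ are solvable, so $\Gamma$ is non-elementary. It therefore contains infinitely many hyperbolic elements, no two of which share a fixed point (Theorem~5.1.3 in~\cite{Bea}). Choose two of them that do not fix $o$, let $g_1, g_2$ be high powers of these, and put $\Sigma = \{g_1^{\pm 1}, g_2^{\pm 1}\}$. Then there are pairwise disjoint closed arcs $I_s \subset \PP \setminus \{o\}$, $s \in \Sigma$, such that $s(\PP \setminus I_{s^{-1}}) \subset I_s$. By induction,
\begin{equation}
\label{eq:pingpong}
 s_1 \cdots s_n \, o \in I_{s_1} \qquad \text{for every reduced word with $n \ge 1$.}
\end{equation}
Hence $g_1, g_2$ freely generate a group $\F$, and $S = \pm 1$ on $\F \setminus \{e\}$. We write $\lvert g \rvert$ for the word length. There are $4 \cdot 3^{n - 1}$ words of length $n \ge 1$.

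For distinct $s, t, u \in \Sigma$, the function $\omega$ has a constant value $\omega(s, t, u)$ on $I_s \times I_t \times I_u$. For $s \ne u$ define the \emph{turn}
\[
 \theta(s, u) = \sum_{t \in \Sigma \setminus \{s, u\}} \omega(s, t, u) .
\]
It plays the role of the sawtooth in~\eqref{eq:bk}. Since $\omega$ is alternating,
\begin{equation}
\label{eq:turn}
 \lvert \theta(s, u) \rvert \le 2 , \qquad \sum_{u \in \Sigma \setminus \{s\}} \theta(s, u) = 0 .
\end{equation}
For a positive integer $R$, let $f(g) = 3^{-\lvert g \rvert/2}$ if $g \in \F$ and $1 \le \lvert g \rvert \le R$, and $f(g) = 0$ otherwise. Note that $\norm{\kht f}_2^2 = \norm{f}_2^2 = \frac43 R$.

\begin{proposition}
\label{prop:four}
We have $\norm{\kht f}_4 \le C R$.
\end{proposition}

\begin{proof}
By~\eqref{eq:det}, $(\kht f)^* = -\kht f$, so $\norm{\kht f}_4^4 = \norm{\kht f * \kht f}_2^2$. The function $\kht f * \kht f$ vanishes when $\lvert g \rvert > 2R$, and its modulus at $e$ is at most $\frac43 R$. At the remaining points its modulus equals that of $f \circledast f$, by Lemma~\ref{lem:product}.

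Fix a reduced word $g = s_1 \cdots s_n$ with $1 \le n \le 2R$. Write $k \in \F$ as a reduced word $s_1 \cdots s_j k'$, where $s_1 \cdots s_j$ is the longest common prefix of $k$ and $g$, and let $l = \lvert k' \rvert$. Then $\lvert k \rvert = j + l$ and $\lvert k^{-1} g \rvert = n - j + l$, so $f(k) f(k^{-1} g)$ is either $3^{-n/2 - l}$ or zero.

Suppose first that $0 < j < n$ and $l \ge 1$. The product is nonzero exactly when $l \le w_j$, where
\[
 w_j = \max\bigl\{ R - \max\{j, n - j\}, \, 0 \bigr\} .
\]
The first letter $t$ of $k'$ differs from $s_j^{-1}$ and $s_{j+1}$. Translating by $(s_1 \cdots s_j)^{-1}$ and using~\eqref{eq:pingpong}, we get $\omega(o, k o, g o) = \omega(s_j^{-1}, t, s_{j+1})$. For given $t$ and $l$ there are $3^{l - 1}$ words $k'$. These terms therefore add up to
\[
 \tfrac13 \, 3^{-n/2} X(g) , \qquad \text{where } X(g) = \sum_{j = 1}^{n - 1} w_j \, \theta(s_j^{-1}, s_{j+1}) .
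\]
There are at most $n - 1$ nonzero terms with $l = 0$. For $j = 0$ or $j = n$, and each $l$ with $1 \le l \le R$, there are $3^l$ terms. Altogether,
\[
 \lvert (f \circledast f)(g) \rvert \le 3^{-n/2} \bigl( \tfrac13 \lvert X(g) \rvert + 4 R \bigr) .
\]

Now let $g$ be uniformly distributed among the words of length $n$. By~\eqref{eq:turn}, $\theta(s_j^{-1}, s_{j+1})$ has mean zero given $s_1, \ldots, s_j$. The summands of $X$ are thus orthogonal, and the mean of $X^2$ is at most $4 n R^2 \le 8 R^3$. It follows that $\sum_{\lvert g \rvert = n} \lvert (f \circledast f)(g) \rvert^2 \le C R^3$. Summing over $n \le 2R$ gives $\norm{\kht f}_4^4 \le C R^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
For a discrete amenable group, the $L_p$ norm of a Fourier multiplier $m$ is at most the $S_p$ norm of the Schur multiplier $m(g h^{-1})$ (Theorem~2.1 in~\cite{NeuRic}). Together with Lemma~\ref{lem:schur}, this proves boundedness when $\Gamma$ is amenable.

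Let $\Gamma$ be non-amenable. By~\eqref{eq:interp}, it suffices to prove unboundedness for $2 < p \le 4$. The $L_p$ norms of a function supported in $\F$ are the same for $\F$ and for $\Gamma$, so we work on $\F$. Proposition~\ref{prop:four} and~\eqref{eq:holder} give
\[
 \norm{\kht f}_p \le \norm{\kht f}_2^{4/p - 1} \norm{\kht f}_4^{2 - 4/p} \le C R^{3/2 - 2/p} .
\]
The functions $(1 + \frac12 \lvert g \rvert) 3^{-\lvert g \rvert/2}$ and $e^{-\lvert g \rvert/R}$ are positive definite on $\F$; see~\cite{FigPic} and~\cite{Haa}, respectively. Their product $\phi$ satisfies $\norm{\phi}_2^2 \le C R^3$ and $\sum_g f(g) \phi(g) \ge C^{-1} R^2$. Lemma~\ref{lem:test} yields $\norm{f}_p \ge C^{-1} R^{2 - 3/p}$. Since $f = \kht[\kht f]$, the norm of $\kht$ is at least $C^{-1} R^{1/2 - 1/p}$ for every $R$.
\end{proof}

\section{Sines and cosines}
\label{sec:sines}

We return to the Lie group $G$, and begin with the operator that will appear in the product $\circledast$.

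\begin{lemma}
\label{lem:sine}
For all real $A_1, A_2, A_3$, the kernel
\[
 \sin \bigl( A_1 e^{u - v} + A_2 e^{v - u} + A_3 e^{-u - v} \bigr)
\]
defines an operator on $L^2(\R)$ of norm at most $C$.
\end{lemma}

\begin{proof}
For $j, k \in \Z$, let $U_{jk}$ be the block of the operator with $u \in [j, j + 1]$ and $v \in [k, k + 1]$. After a translation, its kernel is $\sin \Phi$ on $[0, 1]^2$, where
\begin{gather*}
 \Phi(u, v) = \beta_1 e^{u - v} + \beta_2 e^{v - u} + \beta_3 e^{-u - v} , \\
 \beta_1 = A_1 e^{j - k} , \qquad \beta_2 = A_2 e^{k - j} , \qquad \beta_3 = A_3 e^{-j - k} .
\end{gather*}
Let $\Lambda = \max_i \lvert \beta_i \rvert$. Since $\lvert \sin \Phi \rvert \le \lvert \Phi \rvert$, we have $\norm{U_{jk}} \le C \Lambda$.

We claim that also $\norm{U_{jk}} \le C \Lambda^{-1/6}$ when $\Lambda > 0$. It is enough to prove this for the operator $V$ with kernel $e^{i \Phi}$ on $[0, 1]^2$. The kernel of $V V^*$ at $(u, u')$ is $\int_0^1 \exp(i (P e^{-v} + Q e^v)) \, dv$, where
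\[
 P = (e^u - e^{u'}) (\beta_1 - \beta_3 e^{-s}) , \qquad Q = -(e^u - e^{u'}) \beta_2 e^{-s} , \qquad s = u + u' .
\]
If $P Q \ge 0$, the second derivative of the phase has modulus at least $(\lvert P \rvert + \lvert Q \rvert)/e$ on $[0, 1]$. If $P Q < 0$, the same holds for the third derivative. By van der Corput's lemma (Chapter~VIII of~\cite{Ste}) and the trivial bound $1$, the integral has modulus at most $C (\lvert P \rvert + \lvert Q \rvert)^{-1/3}$. We estimate $V V^*$ by its Hilbert--Schmidt norm, in the variables $u - u'$ and $s$. As $\lvert u - u' \rvert^{-2/3}$ is integrable, we obtain
\[
 \norm{V}^4 \le C \int_0^2 \bigl( \lvert \beta_1 - \beta_3 e^{-s} \rvert + \lvert \beta_2 \rvert \bigr)^{-2/3} ds .
\]
The right-hand side is at most $C \Lambda^{-2/3}$. This is clear if $\lvert \beta_2 \rvert = \Lambda$. If $\lvert \beta_3 \rvert \ge \Lambda/2$, it follows from the substitution $z = \beta_3 e^{-s}$. In the remaining case $\lvert \beta_1 \rvert = \Lambda$ and $\lvert \beta_1 - \beta_3 e^{-s} \rvert \ge \Lambda/2$. The claim is proved.

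Let $\rho(t) = \min\{t, t^{-1/6}\}$ and $\rho(0) = 0$. We have shown that
\[
 \norm{U_{jk}} \le C \bigl( \rho(\lvert A_1 \rvert e^{j - k}) + \rho(\lvert A_2 \rvert e^{k - j}) + \rho(\lvert A_3 \rvert e^{-j - k}) \bigr) .
\]
Since $\sum_{n \in \Z} \rho(t e^n) \le C$ for all $t \ge 0$, the matrix of block norms has row and column sums at most $C$. Schur's test completes the proof.
\end{proof}

On the set $\{c \ne 0\}$, which has full measure in $G$, we use the coordinates
\[
 [x, c, y] = \begin{pmatrix} 1 & x \\ 0 & 1 \end{pmatrix} \begin{pmatrix} 0 & -1/c \\ c & 0 \end{pmatrix} \begin{pmatrix} 1 & y \\ 0 & 1 \end{pmatrix} = \begin{pmatrix} c x & c x y - 1/c \\ c & c y \end{pmatrix} .
\]
We normalise Haar measure as $\lvert c \rvert \, dx \, dc \, dy$, and note that $-[x, c, y] = [x, -c, y]$. If $g = [x, c, y]$, $g' = [x', c', y']$ and $t = y + x' \ne 0$, then matrix multiplication gives
\begin{equation}
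\label{eq:law}
 g g' = \Bigl[ x - \frac{1}{c^2 t}, \; c c' t, \; y' - \frac{1}{c'^2 t} \Bigr] .
\end{equation}
In particular, $\omega(o, g o, g g' o) = S(g) S(g') S(g g') = \sign t$. Define
\[
 \hat f(\xi, c, \eta) = \lvert c \rvert \iint f([x, c, y]) \, e^{-i \xi x - i \eta y} \, dx \, dy .
\]
For even $f$, Plancherel's theorem on $\R^2$ gives
\begin{equation}
\label{eq:plancherel}
 \norm{f}_2^2 = \frac{1}{2 \pi^2} \int_0^\infty \!\! \iint \lvert \hat f(\xi, c, \eta) \rvert^2 \, d\xi \, d\eta \, \frac{dc}{c} .
\end{equation}
Let $\mathscr{D}$ be the class of smooth even functions with compact support in $\{c \ne 0\}$.

\begin{proposition}
\label{prop:sine}
If $f, h \in \mathscr{D}$, then $f \circledast h$ is even, and for all $\xi, \zeta$ and almost every $c'' > 0$,
\begin{equation}
\label{eq:sine}
 \widehat{f \circledast h}(\xi, c'', \zeta) = \frac{2 i}{\pi} \int_0^\infty \!\! \int_0^\infty \!\! \int_\R \hat f(\xi, c, \eta) \, \hat h(\eta, c', \zeta) \sin \Phi \; d\eta \, \frac{dc}{c} \, \frac{dc'}{c'} ,
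\end{equation}
where
\[
 \Phi = \frac{\eta c''}{c c'} + \frac{\xi c'}{c c''} + \frac{\zeta c}{c' c''} .
\]
\end{proposition}

\begin{proof}
Evenness is clear from the definition. Let $\varphi$ be continuous, with compact support in $(0, \infty)$. By~\eqref{eq:law},
\begin{multline*}
 \int \widehat{f \circledast h}(\xi, c'', \zeta) \varphi(c'') \, dc'' \\
 = \iint_{G \times G} f(g) h(g') \, e^{-i \xi x - i \zeta y'} \exp\Bigl( \frac{i \xi}{c^2 t} + \frac{i \zeta}{c'^2 t} \Bigr) \varphi(c c' t) \sign t \; dg \, dg' .
\end{multline*}
Replace the variable $x'$ by $t = y + x'$. The integral of $\lvert c c' \rvert f(g) h(g') e^{-i \xi x - i \zeta y'}$ over $x$, $y$ and $y'$ is a convolution on $\R$ evaluated at $t$, so it equals
\[
 \frac{1}{2 \pi} \int_\R \hat f(\xi, c, \eta) \, \hat h(\eta, c', \zeta) \, e^{i \eta t} \, d\eta .
\]
Substitute $t = c''/(c c')$. All integrals converge absolutely and $\varphi$ is arbitrary. Hence the left-hand side of~\eqref{eq:sine} is
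\[
 \frac{1}{2 \pi} \int_\R \int_\R \int_\R \hat f(\xi, c, \eta) \, \hat h(\eta, c', \zeta) \, e^{i \Phi} \sign(c c') \; d\eta \, \frac{dc}{\lvert c \rvert} \, \frac{dc'}{\lvert c' \rvert} .
\]
Now $\hat f$ is even in $c$, $\hat h$ is even in $c'$, and $\Phi$ is odd in each of $c$ and $c'$. The four choices of signs of $c$ and $c'$ therefore combine to give $4 i \sin \Phi$.
\end{proof}

The same calculation for $f * h$ has no factor $\sign t$, and it produces $\cos \Phi$. For the cosine, Lemma~\ref{lem:sine} is false, as one sees by letting $A_1, A_2, A_3$ tend to zero.

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Let $f, h \in \mathscr{D}$, with $f$ supported in $\{c_0 < \lvert c \rvert < c_1\}$, and put $L = \log(c_1/c_0)$. Write $c'' = e^u$ and $c' = e^v$. For fixed $\xi, \eta, \zeta, c$, the integral over $c'$ in~\eqref{eq:sine} is the operator of Lemma~\ref{lem:sine}, with $A_1 = \eta/c$, $A_2 = \xi/c$ and $A_3 = \zeta c$. Let $N(\eta, \zeta)$ be the norm of $\hat h(\eta, \cdot, \zeta)$ in $L^2((0, \infty), dc'/c')$. By the inequalities of Minkowski and Cauchy--Schwarz,
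\begin{align*}
 \int_0^\infty \lvert \widehat{f \circledast h}(\xi, c'', \zeta) \rvert^2 \, \frac{dc''}{c''}
 & \le C \biggl( \int_{c_0}^{c_1} \!\! \int_\R \lvert \hat f(\xi, c, \eta) \rvert N(\eta, \zeta) \, d\eta \, \frac{dc}{c} \biggr)^2 \\
 & \le C L \int_0^\infty \!\! \int_\R \lvert \hat f(\xi, c, \eta) \rvert^2 \, d\eta \, \frac{dc}{c} \cdot \int_\R N(\eta, \zeta)^2 \, d\eta .
\end{align*}
Integrate over $\xi$ and $\zeta$. By~\eqref{eq:plancherel} and the product rule~\eqref{eq:product},
\[
 \norm{\kht f * \kht h}_2 = \norm{f \circledast h}_2 \le C L^{1/2} \norm{f}_2 \norm{h}_2 .
\]
The functions $\kht h$ are dense in the odd part of $L^2(G)$, and convolution with an odd function annihilates the even part. Hence
\begin{equation}
\label{eq:strip}
 \norm{F}_\infty \le C L^{1/2} \norm{F}_2
\end{equation}
for $F = \kht f$. By approximation in $L^1(G) \cap L^2(G)$, the same holds for every odd $F \in L^2(G)$ with compact support in $\{c_0 < \lvert c \rvert < c_1\}$.

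If $r(g) \le R$, the largest modulus of an entry of $g$ lies between $1/\sqrt2$ and $e^{R/2}$. Split the function in the statement into four odd pieces, according to which entry has the largest modulus. Left and right multiplication by $[0, 1, 0]$ interchange rows and columns up to sign. So each piece has a translate to which~\eqref{eq:strip} applies with $c_0 = \frac12$ and $c_1 = 2 e^{R/2}$. Translations preserve oddness and both norms, and $L \le C R$.
\end{proof}

\section{Decay}
\label{sec:decay}

We first prove the estimate in Theorem~\ref{thm:decay}, and then its optimality.

\begin{proposition}
\label{prop:decay}
Inequality~\eqref{eq:decay} holds for every $p \in [1, \infty]$ and $R \ge 1$.
\end{proposition}

\begin{proof}
By~\eqref{eq:interp}, we may assume that $p \ge 2$. Let $n(g) = \frac12 (m(g) - m(-g))$. Translation by the central element $-e$ is an isometry, so $\norm{n}_{M_p} \le \norm{m}_{M_p}$. Put
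\[
 M = \frac1R \int_R^{2R} \!\! \int_{K \times K} \lvert n(k \Delta_r k') \rvert^2 \, dk \, dk' \, dr .
\]
Let $f(g) = \overline{n(g)} \, e^{-r(g)/2}$ when $R \le r(g) \le 2R$, and $f(g) = 0$ otherwise. This function is odd, and $\norm{f}_2^2 \le C R M$. Theorem~\ref{thm:odd} and~\eqref{eq:holder} give
\[
 \norm{f}_p \le \norm{f}_2^{2/p} \norm{f}_\infty^{1 - 2/p} \le C R^{1/2 - 1/p} \norm{f}_2 \le C R^{1 - 1/p} M^{1/2} .
\]

By Lemma~\ref{lem:alpha}, the function $\phi = \Xi \, \lvert \alpha \rvert^{-1/R}$ is positive definite, and $\phi(e) = 1$. We have $e^{-r/(2R)} \le \lvert \alpha \rvert^{-1/R} \le 2 e^{-r/(2R)}$. Together with~\eqref{eq:xi}, this shows that
\[
 \norm{\phi}_2^2 \le C \int_0^\infty (1 + r)^2 e^{-r/R} \, dr \le C R^3 ,
\]
and that $\phi \ge C^{-1} R e^{-r/2}$ when $R \le r \le 2R$. On this shell $n f = \lvert n \rvert^2 e^{-r/2}$, so Lemma~\ref{lem:test} yields
\[
 C^{-1} R^2 M \le \int_G n f \phi \le \norm{n f}_p \norm{\phi}_2^{2/p} \le C \norm{m}_{M_p} R^{1 + 2/p} M^{1/2} .
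\]
Thus $M^{1/2} \le C \norm{m}_{M_p} R^{-(1 - 2/p)}$, which is~\eqref{eq:decay}.
\end{proof}

\begin{proposition}
\label{prop:sharp}
For $0 < \eps \le 1$, the odd symbol $m_\eps = \alpha \lvert \alpha \rvert^{-1 - \eps}$ satisfies $\norm{m_\eps}_{M_p} \le C \eps^{-\lvert 1 - 2/p \rvert}$ for every $p \in [1, \infty]$.
\end{proposition}

\begin{proof}
Since $\lvert m_\eps \rvert \le 1$, by~\eqref{eq:interp} it suffices to treat $p = \infty$. Fix a smooth function $\chi$ on the complex plane, supported in $\{\frac12 \le \lvert Z \rvert \le 2\}$, such that $\sum_{j \in \Z} \chi(2^{-j} Z) = 1$ for $Z \ne 0$. By Fourier inversion,
\[
 \psi(Z) := \chi(Z) Z \lvert Z \rvert^{-1 - \eps} = \int_{\R^2} e^{i (s \re Z + t \im Z)} \, d\mu(s, t)
\]
for a complex measure $\mu$ of total variation at most $C$, uniformly in $\eps$. With $Z = \overline{z_g} + z_h$, formula~\eqref{eq:alpha} gives
\[
 m_\eps(g^{-1} h) = \overline{u_g} \, u_h \sum_{j \in \Z} (2^{1 - j} y_g)^{\eps/2} (2^{1 - j} y_h)^{\eps/2} \, \psi(2^{-j} Z) .
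\]
As $\lvert Z \rvert \ge y_g + y_h$, the $j$-th term vanishes unless both $y_g$ and $y_h$ are at most $2^{j + 1}$. We may therefore multiply it by the indicators of these two conditions. Each exponential in the formula for $\psi(2^{-j} Z)$ is a unimodular function of $g$ times a unimodular function of $h$. Consequently, $m_\eps(g^{-1} h)$ is the inner product in $\ell^2(\Z; L^2(\lvert \mu \rvert))$ of a vector depending on $g$ and a vector depending on $h$. Their squared norms are at most
\[
 C \sup_{y > 0} \sum_{j \,:\, 2^{j + 1} \ge y} (2^{1 - j} y)^\eps \le \frac{C \, 4^\eps}{1 - 2^{-\eps}} \le \frac{C}{\eps} .
\]
Hence the Schur multiplier with symbol $m_\eps(g h^{-1})$ has norm at most $C/\eps$ on bounded operators on $L^2(G)$. It maps $\lambda(f)$, whose kernel is $f(g h^{-1})$, to $\lambda(m_\eps f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
The inequality is Proposition~\ref{prop:decay}. For optimality, apply Proposition~\ref{prop:sharp} with $\eps = 1/R$, and note that $\lvert m_\eps \rvert = (\cosh \frac r2)^{-1/R} \ge 1/e$ when $r \le 2R$.
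\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $m = S$ and for $m = 1_\Omega$ we have $\lvert m(g) - m(-g) \rvert \ge 1$ almost everywhere. Theorem~\ref{thm:decay} gives $\norm{m}_{M_p} \ge C^{-1} R^{\lvert 1 - 2/p \rvert}$ for every $R \ge 1$. If $p \ne 2$, the right-hand side tends to infinity with $R$.
\end{proof}

\end{document}
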